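\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Exc}{\mathcal{E}}
\newcommand{\Arm}{\mathrm{Arm}}
\newcommand{\Circ}{\mathrm{Circ}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Exceptional times for Gaussian percolation]{Exceptional times for the percolation of Gaussian fields and exceptional planes of the Bargmann--Fock field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nodal domains of the planar Bargmann--Fock field are almost surely bounded. We prove that when this field, or any of a class of similar fields, evolves as a stationary Gaussian process, an unbounded nodal domain appears at a dense set of times of positive Hausdorff dimension. There are two main applications: (1) the Ornstein--Uhlenbeck dynamics has a set of exceptional times of dimension greater than $1/2$, and (2) the Bargmann--Fock field on $\R^3$ has horizontal planes on which its positive set percolates. The proof rests on counting pivotal critical points along the interpolation between a field and an independent copy.
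\end{abstract}
\maketitle

\section{Introduction}

Consider a smooth centred stationary Gaussian field $f$ on $\R^2$ with positive and rapidly decaying correlations. The main example is the \emph{Bargmann--Fock field}, whose covariance kernel is $e^{-|x|^2/2}$. Suppose that $f$ evolves as a stationary Gaussian process $(f_s)_{s\in\R}$, and define the set of \emph{exceptional times}
\[ \Exc=\big\{s\in\R:\ \{f_s>0\}\text{ has an unbounded connected component}\big\}. \]

At a fixed time the picture is well understood. The set $\{f>0\}$ behaves like critical percolation: it satisfies box-crossing estimates, and almost surely all its components are bounded \cite{ale96,bg17,rv19,mv20}. In particular $\Exc$ has Lebesgue measure zero.

Whether $\Exc$ is empty is a finer question. It was raised by Garban and Vanneuville \cite{gv20} in their work on the noise sensitivity of these fields. It is also a question about static fields in three dimensions, since the horizontal sections of the Bargmann--Fock field on $\R^3$ form such an evolution.

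In this paper we prove that exceptional times exist, even for evolutions that are analytic in time. The main idea is taken from the covariance formula of Beliaev, McAuley and Muirhead \cite{bmm}. Along the interpolation between a field and an independent copy, a topological functional changes only at pivotal critical points, and these can be controlled by counting all critical points on the level set. In \cite{bmm} this gives upper bounds on a variance. Here it gives a lower bound on the speed at which percolation events decorrelate.

\subsection{Existence of exceptional times}

The following conditions are in force throughout.

\begin{assumption}[The field]\label{a:field}
We have $f=q*W$, where $W$ is white noise on $\R^2$ and $q\ge0$ is a non-zero Schwartz function, invariant under the symmetries of the square $[-1,1]^2$.
\end{assumption}

The covariance kernel is then $K=q*q$. The Bargmann--Fock field corresponds to $q(x)=\sqrt{2/\pi}\,e^{-|x|^2}$.

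\begin{assumption}[The evolution]\label{a:time}
The map $(s,x)\mapsto f_s(x)$ is a continuous centred Gaussian field with
\[ \E[f_s(x)f_{s'}(x')]=\kappa(s-s')K(x-x'), \]
where $\kappa$ is a H\"older continuous covariance function with $\kappa(0)=1$. For some $a\in(0,2]$ and $c>0$ we have $1-\kappa(s)\ge c|s|^a$ near $s=0$.
\end{assumption}

By Bochner's theorem and Fatou's lemma, the last condition holds with $a=2$ for every non-constant $\kappa$.

\begin{theorem}[Exceptional times]\label{t:main}
Suppose Assumptions \ref{a:field} and \ref{a:time} hold. There is an $\eta\in(0,1)$, depending only on $q$, such that almost surely every non-empty open interval $I$ satisfies
\[ \dim_H(\Exc\cap I)\ \ge\ 1-\frac a2(1-\eta)\ >\ 0 . \]
\end{theorem}

\subsection{Applications to the Bargmann--Fock field}

\subsubsection{Known and conjectured results}

Dynamical Bernoulli percolation was introduced in \cite{hps97}, and the noise sensitivity of crossing events was proved in \cite{bks99}. Schramm and Steif \cite{ss10} showed that exceptional times exist on the triangular lattice, using randomised algorithms and the values of the critical exponents. Garban, Pete and Schramm \cite{gps10} computed their dimension, $31/36$, and proved existence on $\mathbb Z^2$. See \cite{tv23} for another approach and \cite{van21} for Voronoi percolation.

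For smooth Gaussian fields, it was shown in \cite{gv20} that crossings at scale $R$ decorrelate within a time $R^{-c}$, for a small $c>0$. This does not produce exceptional times, for which the decorrelation time must be small compared with the one-arm probability. The sharp methods of \cite{gps10,tv23} rely on independence and on four-arm estimates down to the microscopic scale, and are not directly available for an analytic field.

In three dimensions, Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{drrv23} proved that the excursion sets of the Bargmann--Fock field percolate in sufficiently thick slabs, even at small positive levels. To our knowledge the existence of exceptional times was open for each of the evolutions below.

\subsubsection{Three evolutions}

Taking $\kappa(s)$ to be $e^{-|s|}$, $e^{-s^2/2}$ and $\cos s$ in Theorem~\ref{t:main} gives the following.

\begin{corollary}\label{c:bf}
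There is an $\eta>0$ such that each of the following holds almost surely.
\begin{enumerate}
\item For the Ornstein--Uhlenbeck dynamics of the planar Bargmann--Fock field, the exceptional times form a dense set of dimension at least $(1+\eta)/2$.
\item Let $\Phi$ be the Bargmann--Fock field on $\R^3$. The heights $s$ for which $\{\Phi>0\}\cap(\R^2\times\{s\})$ has an unbounded component form a dense set of dimension at least $\eta$. In particular $\{\Phi>0\}$ percolates in every horizontal slab, however thin.
\item Let $f,\tilde f$ be independent planar Bargmann--Fock fields. The angles $s$ for which $f\cos s+\tilde f\sin s$ has an unbounded nodal domain form a dense set of dimension at least $\eta$.
\end{enumerate}
\end{corollary}

We do not determine the dimension. The exponents of Bernoulli percolation suggest the value $67/72$ in the first case and $31/36$ in the other two (cf.\ \cite{gps10,gv20}). Our method also leaves the following open.

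\begin{question}
Are there times at which $\{f_s=0\}$ has an unbounded component?
\end{question}

\subsection{Interpolation and pivotal points}

Let $\widetilde W$ be an independent copy of $W$, and set
\[ W^t=tW+\sqrt{1-t^2}\,\widetilde W,\qquad t\in[0,1]. \]
We may write $f_s=q*W_s$ for a family of white noises such that $(W_s,W_{s'})$ has the law of $(W,W^t)$ whenever $t=\kappa(s-s')\ge0$. As in \cite{ss10}, we bound the probability that both $W$ and $W^t$ produce a long arm, divided by the square of the arm probability. For evolutions that are smooth in time we need a bound $(1-t)^{-\beta}$ with $\beta<1/2$. A direct adaptation of \cite{ss10} reaches only $\beta=1+o(1)$, and we make two improvements.

The first uses the idea of \cite{bmm}, which builds on \cite{bmr20} (see \cite{mca26} for a recent development). The pivotal measures there have mass at most $(1-t)^{-1/2}$ per unit volume near the diagonal, up to a logarithm. In other words they are essentially bounded in terms of the angle $\arccos t$. We use a pathwise form of this fact, in place of the formula itself. When the noise in a unit square is rotated into an independent copy, there are few angles at which the topology can change. A rotation by a small angle $\theta$ must therefore achieve a fraction of about $\theta$ of the effect of a full resampling, whereas for a smooth functional the fraction is $\theta^2$. This halves $\beta$. The subdivision of a rotation into equal steps appears in \cite{kan11,kko18}, and our count of the pivotal angles follows Yomdin's proof of the quantitative Sard theorem \cite{yom83}.

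The second improvement takes $\beta$ below $1/2$. We show that the two-arm probability is much smaller than the square of the one-arm probability. For Bernoulli percolation this is a theorem of Radhakrishnan and Tassion \cite{rt24} (see also \cite{gm24}). We give a short proof that uses only macroscopic crossings, and so applies to smooth fields.

\subsection{Outline of the paper}
Section \ref{s:main} proves a correlation estimate and deduces Theorem~\ref{t:main}, assuming three propositions. Section \ref{s:piv} proves the one that concerns the interpolation, and Section \ref{s:perc} proves the two that concern percolation. The appendix contains the proofs of some standard lemmas.

\section{A correlation estimate and exceptional times}\label{s:main}

Distances in $\R^2$ are measured in the supremum norm. We write $\Lambda_r=[-r,r]^2$ and $\A(r,R)=\Lambda_R\setminus\mathrm{int}\,\Lambda_r$. A \emph{block} is a closed unit square with corners in $\mathbb Z^2$. Constants $c,C>0$ may change from line to line.

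\subsection{Stability of crossing events}

A \emph{domain} is a closed axis-parallel rectangle or a translate of an annulus $\A(r,R)$. Given a function $g$, we call a path \emph{positive} or \emph{negative} if it lies in $\{g\ge0\}$ or $\{g\le0\}$ respectively.

The \emph{crossing events} of a rectangle are the events that it is crossed horizontally, or vertically, by a path of a given sign. The crossing events of $\A(r,R)$ are:
\begin{itemize}
\item $\Arm^+(r,R)$, $\Arm^-(r,R)$ and $\Arm^0(r,R)$, the events that the two boundary squares are joined by a positive path, a negative path, or a path in $\{g=0\}$;
\item $\Circ^+(r,R)$, the event that the annulus contains a positive loop winding around the origin.
\end{itemize}

The \emph{flats} of a domain $D$ are the plane, the lines containing a side of $D$, and the corners of $D$. For $\tau\ge0$, a point $x$ of a flat $\Pi$ is a \emph{$\tau$-singular zero} of $g$ if
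\[ |g(x)|\le\tau\quad\text{and}\quad|\nabla_\Pi g(x)|\le\tau, \]
where $\nabla_\Pi$ is the gradient along $\Pi$ (zero for a corner). When $\tau=0$ we speak of a \emph{singular zero}. These play the role of the stratified critical points of \cite{bmm}.

If a smooth $g$ has no singular zero in $D$, its zero set in $D$ is a finite disjoint union of loops and arcs, and planar duality holds. That is, a rectangle has a positive horizontal crossing exactly when it has no negative vertical one, and $\Circ^+$ is the complement of $\Arm^-$.

\begin{lemma}[Stability]\label{l:stab}
Let $g_\phi(x)$ be smooth in $(\phi,x)$, with $\phi$ in a compact interval. If no $g_\phi$ has a singular zero in $D$, then the crossing events of $D$ do not depend on $\phi$.
\end{lemma}

We truncate the field as in \cite{mv20}. Fix a smooth $\chi:\R^2\to[0,1]$ with the symmetries of the square, supported in $\Lambda_1$ and equal to $1$ on $\Lambda_{1/2}$. Put
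\[ q_\rho=q\,\chi(\cdot/\rho),\qquad h_\rho=q_\rho*W,\qquad h_{\rho,s}=q_\rho*W_s, \]
\[ \omega(\rho)=e^{-\rho}+\E\sup_{|s|\le1}\|f_s-h_{\rho,s}\|_{C^1(\Lambda_1)} . \]
The restriction of $h_\rho$ to a set depends only on the noise within distance $\rho$ of that set.

\begin{lemma}[Near-singular zeros and truncation]\label{l:approx}
As $\rho\to\infty$, $\omega(\rho)$ decays faster than every power of $\rho$. There are $C,\rho_0$ such that the following hold for $\rho\ge\rho_0$ and $|\ell|\le\omega(\rho)^{1/2}$.
\begin{enumerate}
\item Let $g=f$ or $g=h_\rho-\ell$. For every flat $\Pi$, axis-parallel unit square $B$ and $\tau\ge0$, the probability that $g$ has a $\tau$-singular zero on $\Pi\cap B$ is at most $C\tau^{1/2}$.
\item Let $D$ be a domain contained in a translate of $\Lambda_R$, $R\ge1$. Outside an event of probability at most $CR^2\omega(\rho)^{1/4}$, the same crossing events of $D$ occur for $f$ and for $h_\rho-\ell$.
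\end{enumerate}
\end{lemma}

Both lemmas are proved in the appendix. We also use two known facts.

\emph{The FKG inequality.} Call a function of $W$ increasing if it does not decrease when a non-negative $L^2$ function is added to $W$. Bounded increasing functions are positively correlated. (Apply Harris's inequality to their conditional expectations given the masses of the cells of a fine grid, and refine the grid.) The same is true for white noise on a subset of the plane, and hence after conditioning on the noise in a fixed region. Positive crossings of $f$ and of $h_\rho-\ell$ are increasing events.

\emph{The box-crossing estimates} \cite{bg17,rv19,mv20}. For each $\lambda>0$, the probability that $f$ has a positive horizontal crossing of $[0,\lambda R]\times[0,R]$ stays bounded away from zero as $R\to\infty$.

\subsection{The arm events}

Let $\alpha^+(r,R)$ and $\alpha^0(r,R)$ be the probabilities of $\Arm^+(r,R)$ and $\Arm^0(r,R)$ for $f$. The following is proved in Section \ref{s:arms}.

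\begin{proposition}[Two arms against one]\label{p:arms}
There is an $L\ge200$, depending only on $q$, such that
\[ e(r):=\P\big[f\in\Arm^+(r,2Lr)\cap\Circ^+(r,2r)\big] \]
satisfies $\max\{\alpha^0(2r,Lr),\,1/L\}\le e(r)^2/5$ for all sufficiently large $r$.
\end{proposition}

Fix this $L$ and an integer $\nu$ with $(3/2)^\nu\ge L$. Define $\eps$ and $\eta$ by
\begin{equation}\label{e:const}
L^{20\nu\eps}=5/4,\qquad L^{\eta/2}=3/2 .
\end{equation}
We use a separate truncation at each scale:
\[ r_k=L^k,\qquad\rho_k=r_k^\eps,\qquad g_k=h_{\rho_k}-\omega(\rho_k)^{1/2}, \]
\[ E_k=\big\{g_k\in\Arm^+(r_k,2r_{k+1})\cap\Circ^+(r_k,2r_k)\big\}. \]
Fix a large $n_0$, on which constants may depend. For $n\ge n_0$ let $F_{n,N}$ be the indicator of $E_n\cap\dots\cap E_N$, with $F_{n,N}=1$ if $N<n$. Set
\[ \pi_{n,N}=\E F_{n,N},\qquad e_k=e(r_k),\qquad p_n=\prod_{k=n_0}^{n-1}e_k . \]

For $k\ge n_0$ the event $E_k$ is increasing and depends only on the noise in $\A(r_k/2,3r_{k+1})$. These annuli are disjoint for indices that differ by at least two. By Lemma \ref{l:approx}, $|\P[E_k]-e_k|$ is summable in $k$. Proposition \ref{p:arms} and the FKG inequality therefore give
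\begin{equation}\label{e:lower}
e_k\ge(5/L)^{1/2},\qquad\pi_{n,N}\ge c\prod_{k=n}^Ne_k .
\end{equation}

\begin{theorem}[Correlation estimate]\label{t:corr}
There is a $C$ such that, for all $N\ge n_0$ and $t\in[0,1)$,
\[ \E\big[F_{n_0,N}(W)F_{n_0,N}(W^t)\big]\le C(1-t)^{-(1-\eta)/2}\,\pi_{n_0,N}^2 . \]
\end{theorem}

\subsection{Interpolation and resampling}

The restrictions of $W$ to the blocks are independent. For a block $B$ we define three operators on square-integrable functions of $W$:
\begin{itemize}
\item $P_B$ averages over the noise in $B$;
\item $T_{B,t}$ replaces $W$ by $W^t$ in $B$ and averages over $\widetilde W$;
\item $Q_{B,\gamma}=(1-\gamma)I+\gamma P_B$ resamples $B$ with probability $\gamma$.
\end{itemize}
All these operators are self-adjoint and commute. Let $T_t$ and $Q_\gamma$ be the products of $T_{B,t}$ and $Q_{B,\gamma}$ over all blocks, so that $\E[F(W)F(W^t)]=\langle F,T_tF\rangle$. Since $T_{B,t}$ multiplies the $j$-th Wiener chaos of the block by $t^j$,
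\begin{equation}\label{e:trivial}
0\le T_t\le T_{t'}\le Q_{1-t'}\qquad\text{for }0\le t\le t'\le1 .
\end{equation}
If $F$ depends on finitely many blocks, it has the orthogonal decomposition
\[ F=\sum_SF_S,\qquad F_S=\prod_{B\in S}(I-P_B)\prod_{B\notin S}P_B\,F, \]
indexed by finite sets of blocks, and $\langle F,Q_\gamma F\rangle=\sum_S(1-\gamma)^{|S|}\|F_S\|^2$.

For $t=\cos(\pi/2m)$, \eqref{e:trivial} compares the interpolation with resampling at a rate of order $m^{-2}$. For our events the rate can be raised almost to $m^{-1}$.

\begin{proposition}[Interpolation dominates resampling]\label{p:int}
Let $n_0\le n\le N\le M$ and $R=r_M$, and let $1\le m\le R$ be an integer. Then $F=F_{n,N}$ satisfies
\[ \langle F,T_{\cos(\pi/2m)}F\rangle\le\langle F,Q_\gamma F\rangle+C/R,\qquad\text{where }\gamma=R^{-10\eps}/m . \]
\end{proposition}

\begin{proposition}[The effect of resampling]\label{p:res}
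For $n_0\le n\le N$ and $\gamma\in(0,1]$,
\[ \langle F_{n,N},Q_\gamma F_{n,N}\rangle\le\pi_{n,N}^2\big(1+C\,3^{-n}p_n^2\,\gamma^{-2}\big). \]
\end{proposition}

These are proved in Sections \ref{s:piv} and \ref{s:alg} respectively.

\begin{proof}[Proof of Theorem \ref{t:corr}]
Let $m\ge1$ be the least integer with $\cos(\pi/2m)\ge t$, so that $m\le C(1-t)^{-1/2}$. By \eqref{e:trivial} it suffices to prove the bound $Cm^{1-\eta}\pi_{n_0,N}^2$ when $t=\cos(\pi/2m)$. In that case $1-t\ge m^{-2}$.

Put $\lambda_n=(2/3)^np_n$. By \eqref{e:lower} we have $L^{-1/2}\le\lambda_{n+1}/\lambda_n\le2/3$ and $\lambda_n\ge L^{-n/2}$. Let $n\ge n_0$ be the least index with $\lambda_n\le1/m$. Then
\begin{equation}\label{e:n}
c/m\le\lambda_n\le1/m,\qquad m\le L^{n/2}.
\end{equation}
Discarding the events $E_{n-1}$ and $E_{\nu n-1}$, we have $F_{n_0,N}\le F^{(1)}F^{(2)}F^{(3)}$, where
\[ F^{(1)}=F_{n_0,\min\{N,n-2\}},\qquad F^{(2)}=F_{n,\min\{N,\nu n-2\}},\qquad F^{(3)}=F_{\nu n,N}. \]
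These three functions depend on disjoint regions of the noise. Write $\pi^{(i)}$ for their means.

For the inner scales we use the trivial bound $\langle F^{(1)},T_tF^{(1)}\rangle\le\pi^{(1)}$.

For the middle scales we apply Proposition \ref{p:int} with $M=\nu n$, and then Proposition \ref{p:res}. By \eqref{e:const} we have $\gamma^{-2}=(5/4)^nm^2$, while $3^{-n}p_n^2=(3/4)^n\lambda_n^2\le(3/4)^nm^{-2}$. Also $(\pi^{(2)})^2\ge c/R$ by \eqref{e:lower}. Hence
\[ \langle F^{(2)},T_tF^{(2)}\rangle\le C(\pi^{(2)})^2 . \]

For the outer scales we use \eqref{e:trivial} and Proposition \ref{p:res} with $\gamma=1-t\ge m^{-2}$. Since $3^{-\nu n}\le L^{-2n}\le m^{-4}$, we obtain
\[ \langle F^{(3)},T_tF^{(3)}\rangle\le C(\pi^{(3)})^2 . \]

The FKG inequality and \eqref{e:lower} give $\pi_{n_0,N}\ge c\,\pi^{(1)}\pi^{(2)}\pi^{(3)}$ and $\pi^{(1)}\ge cp_n$. Multiplying the three bounds,
\[ \langle F_{n_0,N},T_tF_{n_0,N}\rangle\le C\pi_{n_0,N}^2/p_n . \]
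Finally, \eqref{e:const} and \eqref{e:n} give $1/p_n=L^{-\eta n/2}/\lambda_n\le Cm^{1-\eta}$.
\end{proof}

\subsection{Proof of the existence of exceptional times}

\begin{proof}[Proof of Theorem \ref{t:main}]
Fix $0<\beta<1-a(1-\eta)/2$. Let $I=[0,s_1]$, where $s_1\le1$ is small enough that $0\le\kappa(s)\le1-c|s|^a$ for $|s|\le s_1$. Define random measures on $I$ by
\[ \mu_N(ds)=\pi_{n_0,N}^{-1}F_{n_0,N}(W_s)\,ds . \]
Then $\E\mu_N(I)=s_1$. By Theorem \ref{t:corr}, the expectation of the energy
\[ \iint|s-s'|^{-\beta}\mu_N(ds)\mu_N(ds') \]
is bounded in $N$, and this energy dominates $\mu_N(I)^2$. By the Paley--Zygmund and Markov inequalities there are $c,C$ such that, for each $N$, with probability at least $c$ the measure $\mu_N$ has mass at least $s_1/2$ and energy at most $C$. With probability at least $c$ this happens for infinitely many $N$. A subsequential weak limit $\mu$ is then a non-zero measure of finite energy. For every $k\ge n_0$, its support lies in the closure of $\{s\in I:W_s\in E_k\}$.

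By Markov's inequality, the decay of $\omega$ and the Borel--Cantelli lemma, almost surely
\[ \sup_{s\in I}\ \sup_{\Lambda_{2r_{k+1}}}|f_s-h_{\rho_k,s}|<\omega(\rho_k)^{1/2}\qquad\text{for all large }k . \]
Take such a $k$, and take $s$ in the support of $\mu$. By continuity there is an $s'\in I$ with $W_{s'}\in E_k$ such that $f_s>h_{\rho_k,s'}-\omega(\rho_k)^{1/2}$ on $\Lambda_{2r_{k+1}}$. So $\{f_s>0\}$ contains a crossing of $\A(r_k,2r_{k+1})$ and a circuit in $\A(r_k,2r_k)$. The $k$-th crossing meets the $k$-th and $(k+1)$-th circuits, and hence $s\in\Exc$.

Thus with positive probability $\Exc\cap I$ carries a probability measure of finite energy. This event is a projection of a Borel set, so it is universally measurable. It is invariant under spatial translations, and these act in a mixing way because $K$ vanishes at infinity. It therefore has probability one, and Frostman's energy criterion gives $\dim_H(\Exc\cap I)\ge\beta$ almost surely. By stationarity the same holds for every short interval with rational endpoints. Letting $\beta$ increase along a sequence completes the proof.
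\end{proof}

\section{Analysis of the pivotal points along the interpolation}\label{s:piv}

In this section we prove Proposition \ref{p:int}. We keep its notation and put $\theta=\pi/2m$. By increasing $C$ we may assume that $R$ is large.

\subsection{Counting the pivotal steps}

Fix a block $B$, and let $V_B$ be its closed $\rho_M$-neighbourhood. For $\phi\in[0,\pi/2]$ define
\[ W(\phi)=\begin{cases}W\cos\phi+\widetilde W\sin\phi&\text{in }B,\\ W&\text{outside }B.\end{cases} \]
Each $W(\phi)$ is a white noise. Let $g_{k,\phi}$ be the field $g_k$ built from it. For $k\le M$, this field does not depend on $\phi$ outside $V_B$.

Call $\phi$ \emph{singular} if, for some $n\le k\le N$, the field $g_{k,\phi}$ has a singular zero in $V_B$ on a flat of one of the two annuli that define $E_k$. Let $J_B$ be the number of \emph{steps} $[l\theta,(l+1)\theta]$, $0\le l<m$, that contain a singular angle. Only these steps can be pivotal.

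\begin{lemma}\label{l:count}
We have $\P[J_B>R^{5\eps}]\le CR^{-3}$.
\end{lemma}

\begin{proof}
Put $\tau=R^{-10}$, and fix an integer $d$ with $\eps(d-1)\ge10$. Cover $V_B$ by at most $CR^{4\eps}$ closed squares of side $R^{-\eps}$, which we call cells. Write
\[ g_{k,\phi}=A_{k,0}+A_{k,1}\cos\phi+A_{k,2}\sin\phi . \]
Up to a bounded constant, each $A_{k,i}$ is the convolution of $q_{\rho_k}$ with a white noise restricted to $B$ or to its complement. Each of its derivatives therefore has uniformly bounded variance. By Sobolev embedding, its $C^{d+1}$ norm on a unit square has uniformly bounded moments of all orders. Hence there is an event $\mathcal N$, of probability at least $1-CR^{-3}$, on which all the $A_{k,i}$ have $C^{d+1}$ norm at most $R^{\eps/2}$ on all cells.

Fix a cell, an index $k$ and a flat. There are at most $CMR^{4\eps}$ such triples. Replace each $A_{k,i}$ by its Taylor polynomial of degree $d$ at the centre of the cell, and call the resulting family $\hat g_\phi$. On $\mathcal N$, the values and gradients of $\hat g_\phi$ and $g_{k,\phi}$ differ on the cell by at most $CR^{\eps/2-\eps d}\le\tau$.

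Let $\Theta$ be the set of $\phi\in[0,\pi/2]$ for which $\hat g_\phi$ has a $\tau$-singular zero on the flat within the cell. The corresponding points $(\cos\phi,\sin\phi,x)$ form a subset of $\R^4$ defined by boundedly many polynomial inequalities of bounded degree. Such a set has a bounded number of connected components, whatever the coefficients \cite{bcr98}. So $\Theta$ is a union of at most $C$ intervals.

On $\mathcal N$, the set $\Theta$ contains every singular angle that arises from our triple. Moreover, for each $\phi\in\Theta$, the field $g_{k,\phi}$ has a $2\tau$-singular zero on the flat within the cell. Since $g_{k,\phi}$ has the law of $g_k$, Lemma \ref{l:approx}(1) and Fubini's theorem give
\[ \E\big[|\Theta|\,\mathbf 1_{\mathcal N}\big]\le CR^{-5}. \]
By Markov's inequality and a union bound, the probability that $\mathcal N$ holds and some triple has $|\Theta|\ge\theta$ is at most $CMR^{4\eps}mR^{-5}\le CR^{-3}$. An interval shorter than $\theta$ meets at most two steps. So on the remaining event $J_B\le CMR^{4\eps}\le R^{5\eps}$.
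\end{proof}

\subsection{Interpolation in one block}

Put $\gamma_0=R^{-5\eps}/m$, and abbreviate $T_B=T_{B,\cos\theta}$ and $Q_B=Q_{B,\gamma_0}$. We need the next estimate for averages of $F$ as well as for $F$ itself. It holds for them because the singular angles are determined locally.

\begin{lemma}\label{l:block}
Let $U$ be a finite product of operators of the form $T_{B',t'}$ or $Q_{B',\gamma'}$, over blocks $B'$ at distance greater than $2\rho_M$ from $B$. Then $G=UF$ satisfies
\[ \langle G,(T_B-Q_B)G\rangle\le CR^{-3}. \]
\end{lemma}

\begin{proof}
Let $\Delta_l=G(W((l+1)\theta))-G(W(l\theta))$ for $0\le l<m$. Each pair $(W(l\theta),W((l+1)\theta))$ has the law of $(W,W(\theta))$, and $W(\pi/2)$ is $W$ with $B$ resampled. Therefore
\begin{equation}\label{e:cov}
2\langle G,(I-P_B)G\rangle=\E\Big[\Big(\sum_l\Delta_l\Big)^2\Big],\qquad
2m\langle G,(I-T_B)G\rangle=\E\Big[\sum_l\Delta_l^2\Big].
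\end{equation}

We claim that, almost surely, $\Delta_l=0$ for every step that contains no singular angle. The operator $U$ alters the noise in the blocks $B'$ using auxiliary randomness, in a way that preserves its law, and then averages over that randomness. Use the same alteration for all $\phi$. On a neighbourhood of $V_B$ the altered fields coincide with $g_{k,\phi}$, so they have no singular zero in $V_B$ during the step. Outside $V_B$ they do not depend on $\phi$, and almost surely they have no singular zero there, by Lemma \ref{l:approx}(1). By Lemma \ref{l:stab} the value of $F$ is the same at both ends of the step. Averaging over the alteration proves the claim.

So at most $J_B$ of the $\Delta_l$ are non-zero. Since $0\le G\le1$, the Cauchy--Schwarz inequality gives
\[ \Big(\sum_l\Delta_l\Big)^2\le R^{5\eps}\sum_l\Delta_l^2+\mathbf 1_{J_B>R^{5\eps}} . \]
Taking expectations, and using \eqref{e:cov} and Lemma \ref{l:count}, we get
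\[ \gamma_0\langle G,(I-P_B)G\rangle\le\langle G,(I-T_B)G\rangle+CR^{-3}. \]
This is the assertion, because $T_B-Q_B=\gamma_0(I-P_B)-(I-T_B)$.
\end{proof}

\subsection{Interpolation in all blocks}

\begin{proof}[Proof of Proposition \ref{p:int}]
The function $F$ depends on at most $CR^2$ blocks. Let $\mathcal C=\{B_1,B_2,\dots\}$ be any set of these blocks at mutual distances greater than $2\rho_M$. We have the telescoping identity
\[ \prod_iT_{B_i}-\prod_iQ_{B_i}=\sum_iU_i(T_{B_i}-Q_{B_i})U_i,\qquad U_i=\prod_{j<i}Q_{B_j}^{1/2}\prod_{j>i}T_{B_j}^{1/2}. \]
Since $T_{B,t}^{1/2}=T_{B,\sqrt t}$ and $Q_{B,\gamma}^{1/2}=Q_{B,1-\sqrt{1-\gamma}}$, Lemma \ref{l:block} applies to each $U_i$. For the blocks outside $\mathcal C$ we use $0\le T_B\le I$. This gives
\begin{equation}\label{e:sparse}
\langle F,T_{\cos\theta}F\rangle\le\Big\langle F,\prod_iT_{B_i}F\Big\rangle\le\sum_S(1-\gamma_0)^{|S\cap\mathcal C|}\|F_S\|^2+C/R .
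\end{equation}

We now choose $\mathcal C$ at random. Let $H=\lceil2\rho_M\rceil+2$, and mark each of the blocks on which $F$ depends independently with probability $H^{-2}$. Put a block in $\mathcal C$ if it is marked and no other marked block has its centre within distance $H$ of its centre. Each block belongs to $\mathcal C$ with probability at least $cH^{-2}$. These events are independent for blocks whose centres are more than $2H$ apart, and every $S$ contains at least $|S|/(4H+1)^2$ such blocks. Hence
\[ \E(1-\gamma_0)^{|S\cap\mathcal C|}\le(1-c\gamma_0H^{-4})^{|S|}\le(1-R^{-10\eps}/m)^{|S|}, \]
where we used $H\le CR^\eps$. Averaging \eqref{e:sparse} over $\mathcal C$ completes the proof.
\end{proof}

\section{Percolation arguments}\label{s:perc}

\subsection{Comparison of arm probabilities}\label{s:arms}

The FKG inequality gives $\alpha^0\le(\alpha^+)^2$. We show that a constant factor is gained at each scale. Constants in this subsection depend only on $q$.

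\begin{lemma}\label{l:strict}
There is a $c_1\in(0,1)$ such that, for each $j\ge1$ and all $r$ large enough in terms of $j$,
\[ \alpha^0(r,100^jr)\le2(1-c_1)^j\,\alpha^+(r,100^jr)^2 . \]
\end{lemma}

\begin{proof}
All events in this proof refer to $h_{\sqrt r}$, and $r$ is large. By Lemma \ref{l:approx}(2), the box-crossing estimates hold for this field at the scales considered, with constants independent of $j$. Let $A^\pm=\Arm^\pm(r,100^jr)$. We have $\Arm^0\subset A^+\cap A^-$, and $\P[A^+]=\P[A^-]$ stays bounded below as $r\to\infty$. By Lemma \ref{l:approx}(2) again, it suffices to show that
\begin{equation}\label{e:strict}
\P[A^+\cap A^-]\le(1-c_1)^j\,\P[A^+]\P[A^-].
\end{equation}

\emph{Step 1: events at one scale.} Fix $1\le i\le j$, and measure lengths in units of $100^{i-1}r$. Let $\mathcal G$ be the event that there are positive circuits in $\A(1,2)$ and $\A(30,60)$, a positive vertical crossing of $[-1,1]\times[1,11]$, and a positive horizontal crossing of $[-1,60]\times[9,11]$. Then $\P[\mathcal G]\ge c_0>0$. Fix an integer $b\ge2/c_0^2$, and put $\delta=1/(3b)$.

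Write
\[ \mathsf R(w,w')=[10-w,10+w]\times[10-w',10+w'], \]
and let $\sigma(w,w')$ be the probability that this rectangle has a positive horizontal crossing. As $(w,w')$ runs over the pairs $(3-l/b,\,2+(l-1)/b)$, $1\le l\le b$, the differences in the next display form a telescoping sum. We can therefore choose $w,w'\in[2,3]$ such that
\begin{equation}\label{e:pigeon}
\sigma(w,w'+3\delta)-\sigma(w+3\delta,w')\le1/b .
\end{equation}

Let $X_i$ be the restriction of the noise to $\mathsf R(w+\delta,w'+\delta)$. Let $C^+$ be the event of a positive horizontal crossing of $\mathsf R(w,w'+3\delta)$, and $C^-$ that of a negative vertical crossing of $\mathsf R(w+3\delta,w')$. The event $C^0$ of a positive horizontal crossing of $\mathsf R(w,w')$ is determined by $X_i$. Splitting according to $C^0$, and using duality and \eqref{e:pigeon}, we get
\begin{equation}\label{e:excl}
\E\big[\P[C^+|X_i]\,\P[C^-|X_i]\big]\le\P[C^+\setminus C^0]+\P[C^-\cap C^0]\le c_0^2/2 .
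\end{equation}

Put $y_\pm=10\pm(w'+2\delta)$. Let $\mathcal D^+$ be the event that each of the following seven rectangles has a negative crossing in its long direction:
\begin{gather*}
[10-w,10+w]\times[y_+,y_++\delta],\qquad[9,10]\times[y_+,20],\qquad[-10,10]\times[19,20],\\
[-10,-9]\times[-20,20],\qquad[-10,10]\times[-20,-19],\\
[9,10]\times[-20,y_-],\qquad[10-w,10+w]\times[y_--\delta,y_-].
\end{gather*}
These crossings form a barrier that runs around the origin from just above $\mathsf R(w,w')$ to just below it. The event $\mathcal D^+$ is decreasing, does not depend on $X_i$, and has probability at least some $c_2>0$. A negative vertical crossing of $\mathsf R(w,w'+3\delta)$ would close the barrier into a negative circuit. Hence, almost surely,
\begin{equation}\label{e:force}
A^+\cap\mathcal D^+\subset C^+ .
\end{equation}
Define $\mathcal D^-$ in the same way after exchanging the two coordinates, the two signs, and $w$ with $w'$. Then $A^-\cap\mathcal D^-\subset C^-$.

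\emph{Step 2: the gain at one scale.} Let $\P'$ and $\E'$ denote conditioning on $X_1,\dots,X_{i-1}$. In the present units these variables involve only the noise in $\Lambda_{1/5}$, so they do not affect the events of Step~1. Let $\hat A^\pm\supset A^\pm$ be the event that there are paths of the given sign from the inner boundary of the original annulus to $\partial\Lambda_2$, and from $\partial\Lambda_{30}$ to its outer boundary. Put
\[ \psi_1^\pm=\P'[A^\pm\cap\mathcal D^\pm|X_i],\qquad\psi_2^\pm=\P'[A^\pm\setminus\mathcal D^\pm|X_i],\qquad z^\pm=\P'[\hat A^\pm]\,\P[\mathcal D^\pm]. \]

We have $\hat A^+\cap\mathcal G\subset A^+$, and $\hat A^+\cap\mathcal G$ is independent of $\mathcal D^+$. So the FKG inequality gives $\E'\psi_1^+\ge c_0z^+$. On the other hand $\hat A^+$ is independent of $(X_i,\mathcal D^+,C^+)$. So \eqref{e:force} and the FKG inequality given $X_i$ yield
\[ \psi_1^+\le\P'[\hat A^+]\,\P[\mathcal D^+\cap C^+|X_i]\le z^+\,\P[C^+|X_i]. \]
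The same two bounds hold for the other sign. Together with \eqref{e:excl} they give
\[ \Cov'[\psi_1^+,\psi_1^-]\le-\tfrac12c_0^2z^+z^-\le-c_1\P'[A^+]\P'[A^-],\qquad c_1=\tfrac12c_0^2c_2^2 . \]
Since $\mathcal D^\pm$ do not depend on $X_i$, both $\psi^+_1$ and $\psi^+_2$ are increasing in $X_i$, and both $\psi^-_1$ and $\psi^-_2$ are decreasing. The other three covariances between a $\psi^+$ and a $\psi^-$ are therefore non-positive. Adding the four covariances, we find
\[ \E'\big[\P'[A^+|X_i]\,\P'[A^-|X_i]\big]\le(1-c_1)\P'[A^+]\P'[A^-]. \]

\emph{Step 3: iteration.} Let
\[ \varphi_i=\E\big[\P[A^+|X_1,\dots,X_i]\,\P[A^-|X_1,\dots,X_i]\big]. \]
Step 2 shows that $\varphi_i\le(1-c_1)\varphi_{i-1}$. Also $\varphi_0=\P[A^+]\P[A^-]$, and $\P[A^+\cap A^-]\le\varphi_j$ by the FKG inequality given $X_1,\dots,X_j$. This proves \eqref{e:strict}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:arms}]
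Let $L=2\cdot100^j$ and $R=Lr$, with $r$ large. Intersect $\Arm^+(2r,R)$ with $\Arm^+(r,4r)$ and $\Arm^+(R/2,2R)$, and with the events of positive circuits in $\A(r,2r)$, $\A(2r,4r)$ and $\A(R/2,R)$. The FKG inequality and the box-crossing estimates then give $e(r)\ge c\,\alpha^+(2r,R)$.

Next, with probability at least $c$, the field $f$ has both a positive horizontal crossing of $[-R,R]\times[R,2R]$ and a negative one of $[-R,R]\times[-2R,-R]$. Indeed these events are independent for $h_{\sqrt r}$, and Lemma \ref{l:approx}(2) applies. When both occur, a path in $\{f=0\}$ crosses $[-R,R]\times[-2R,2R]$ horizontally. This path meets $\{0\}\times[-2R,2R]$, which is covered by $L$ translates of $\Lambda_{2r}$ centred on it. Hence $\alpha^0(2r,R)\ge c/L$.

The constants here do not depend on $j$. By Lemma \ref{l:strict},
\[ \max\{\alpha^0(2r,R),1/L\}\le C(1-c_1)^je(r)^2, \]
and it remains to take $j$ large.
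\end{proof}

\subsection{Exploration of the nodal lines}\label{s:alg}

An \emph{algorithm} reads the noise one block at a time, choosing each block from what it has read so far and from auxiliary randomness. Its \emph{revealment} is the largest probability with which a given block is read. The next inequality is due to Schramm and Steif \cite{ss10}. Their proof applies to any product space, and we recall it in the appendix.

\begin{lemma}\label{l:ss}
Suppose $F\in L^2$ depends on finitely many blocks and is determined by an algorithm with revealment $\delta$. Then $\sum_{|S|=j}\|F_S\|^2\le j\delta\|F\|^2$ for every $j\ge1$. Consequently
\[ \langle F,Q_\gamma F\rangle\le(\E F)^2+\delta\gamma^{-2}\|F\|^2 . \]
\end{lemma}

We apply it to an exploration of the zero set, in the spirit of \cite{ss10,dm23}.

\begin{lemma}\label{l:alg}
For $k\ge n_0$, the event $E_k$ is almost surely determined by an algorithm that reads only blocks in $\A(r_k/2,3r_{k+1})$ and has revealment at most $C3^{-k}p_k^2$.
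\end{lemma}

\begin{proof}
Choose $u$ uniformly in $(r_k,2r_k)$ and $u'$ uniformly in $(-r_k,r_k)$. Put
\[ \Sigma=\partial\Lambda_u\cup(\R\times\{u'\}),\qquad D=\A(r_k,2r_{k+1}). \]
To \emph{inspect} a block means to read all blocks within distance $\rho_k$ of it, which determines $g_k$ on it. First inspect the blocks that meet $\Sigma\cap D$. Then, for as long as possible, inspect a new block that touches a zero of $g_k$ already known to be joined to $\Sigma$ within $\{g_k=0\}\cap D$. At the end we know $g_k$ on $\Sigma\cap D$, and we know every component of $\{g_k=0\}\cap D$ that meets $\Sigma$.

\emph{This determines $E_k$.} Almost surely $g_k$ has no singular zero. By duality it is then enough to determine $\Arm^\pm$ for $D'=D$ and for $D'=\A(r_k,2r_k)$. Let $Z$ be the union of the components of $\{g_k=0\}\cap D'$ that meet $\Sigma$; this set is known.

The set $\Sigma$ cuts $D'$ into four topological discs, each of which meets $\partial D'$ in a single arc. A component of the zero set outside $Z$ lies in one of these four pieces. Either alone or together with part of that arc, it bounds a disc disjoint from $\Sigma$ and from $Z$. There are finitely many such discs, and any two are nested or disjoint. Removing them from a component of $D'\setminus Z$ leaves it connected, and does not change which boundary squares it touches. So we know which nodal domains in $D'$ meet $\Sigma$ and both boundary squares, and we know their signs. Every crossing of $D'$ meets $\Sigma$, so $\Arm^\pm$ are determined.

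\emph{The revealment.} We may assume that $k$ is large. Put $b_i=e_i^2/4$ for $n_0\le i<k$. By Proposition~\ref{p:arms} and Lemma \ref{l:approx}(2),
\begin{equation}\label{e:bi}
\P\big[g_k\in\Arm^0(2r_i,r_{i+1})\big]\le b_i\qquad\text{and}\qquad1/L\le b_i .
\end{equation}
Let $i_0$ be the least index with $r_{i_0}\ge\rho_k+2$. Then $n_0\le i_0\le k$, and $L^{i_0}\le C(5/4)^k$ by \eqref{e:const}.

Fix a block with centre $v$, and let $z$ be the distance from $v$ to $\Sigma$. This variable is independent of $W$, and $\P[z\le x]\le Cx/r_k$ for all $x>0$. Suppose that the block is read and that $z\ge r_j$, where $i_0\le j\le k$. Then the zero set crosses each annulus $v+\A(2r_i,r_{i+1})$ with $i_0\le i<j$. These annuli are more than $2\rho_k$ apart, so the crossings are independent. Decompose according to the largest such $j$, taking $j=i_0$ if there is none. By \eqref{e:bi}, the block is read with probability at most
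\[ C\sum_{j=i_0}^kL^{j-k}\prod_{i=i_0}^{j-1}b_i\ \le\ Ck\prod_{i=i_0}^{k-1}b_i\ \le\ CkL^{i_0}\prod_{i=n_0}^{k-1}b_i\ \le\ Ck\Big(\frac5{16}\Big)^kp_k^2 . \]
Since $5/16<1/3$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:res}]
Run the algorithms of Lemma \ref{l:alg} for $k=N,N-1,\dots,n$, with independent auxiliary randomness, and stop as soon as some $E_k$ fails. This determines $F_{n,N}$.

Stage $k$ is reached only if $E_{k+2},\dots,E_N$ hold, and these events are independent of the $k$-th algorithm. By the FKG inequality and \eqref{e:lower}, $\pi_{k+2,N}\le C\pi_{n,N}p_n/p_k$. The revealment is therefore at most
\[ C\sum_{k=n}^N\pi_{k+2,N}\,3^{-k}p_k^2\le C\pi_{n,N}\sum_{k=n}^N3^{-k}p_kp_n\le C\pi_{n,N}\,3^{-n}p_n^2 . \]
Since $\|F_{n,N}\|^2=\pi_{n,N}$, Lemma \ref{l:ss} gives the result.
\end{proof}

\appendix
\section{Proofs of the standard lemmas}

\begin{proof}[Proof of Lemma \ref{l:stab}]
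This is the isotopy argument used in \cite[Section 4]{bmm}. We define a vector field $v$ near each point $(\phi,x)$ with $x\in D$. If $g_\phi(x)\ne0$, which is the case at the corners, take $v=0$. Otherwise take
\[ v=-\partial_\phi g\,\frac{\nabla_\Pi g}{|\nabla_\Pi g|^2}, \]
where $\Pi$ is the line containing the side of $D$ through $x$ if there is one, and the plane if not. A partition of unity gives a smooth time-dependent vector field that vanishes at the corners, is tangent to the sides, and satisfies $\partial_\phi g+v\cdot\nabla g=0$ on the zero set. Its flow is an isotopy of $D$ that preserves each side and transports the sets $\{g_\phi=0\}$, $\{g_\phi>0\}$ and $\{g_\phi<0\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:approx}]
The Sobolev norm $\|q-q_\rho\|_{H^2}$ decays faster than every power of $\rho$. The field $f_s(x)-h_{\rho,s}(x)$ and its first spatial derivatives have variances at most $C\|q-q_\rho\|_{H^2}^2$. Their increments have variances at most
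\[ C\|q-q_\rho\|_{H^2}^2\big(|s-s'|^{a'}+|x-x'|^2\big), \]
where $a'$ is a H\"older exponent of $\kappa$. Dudley's bound then gives the decay of $\omega$.

(1) The vector $(f(0),\nabla f(0))$ is non-degenerate, because the spectral density of $f$ is positive near the origin. So for large $\rho_0$ the vector $(g(x),\nabla_\Pi g(x))$ has a uniformly bounded density. By Sobolev embedding, $\|g\|_{C^2(B)}$ has a uniformly bounded third moment.

We may assume $0<\tau\le1$. Outside an event of probability $C\tau^{1/2}$ we have $\|g\|_{C^2(B)}\le\tau^{-1/6}$. Let $i=\dim\Pi$, and take a $\tau$-net of $\Pi\cap B$ with at most $C\tau^{-i}$ points. A $\tau$-singular zero then forces $|(g,\nabla_\Pi g)|\le C\tau^{5/6}$ at a point of the net. This has probability at most $C\tau^{-i+5(i+1)/6}\le C\tau^{1/2}$.

(2) Put $\tau=2\omega(\rho)^{1/2}$. By Markov's inequality and (1), outside an event of probability $CR^2\omega(\rho)^{1/4}$ the following both hold on $D$: the values and gradients of $f$ and $h_\rho-\ell$ differ by at most $\tau$, and $f$ has no $\tau$-singular zero. Lemma \ref{l:stab} then applies to the linear path between the two fields.
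\end{proof}

\begin{proof}[Proof of Lemma \ref{l:ss}]
Put $G=\sum_{|S|=j}F_S$. Let $\mathcal J$ be the set of blocks read, and let $\mathcal F$ be the $\sigma$-algebra generated by the run of the algorithm. Given $\mathcal F$, the unread blocks keep their original law. As a function of these blocks, $G$ has degree-$j$ part $\sum_{|S|=j,\,S\cap\mathcal J=\emptyset}F_S$. Hence
\[ \big\|\E[G|\mathcal F]\big\|^2=\|G\|^2-\E\,\Var[G|\mathcal F]\le\sum_{|S|=j}\P[S\cap\mathcal J\ne\emptyset]\,\|F_S\|^2\le j\delta\|G\|^2 . \]
Since $F$ is $\mathcal F$-measurable, $\|G\|^2=\langle F,\E[G|\mathcal F]\rangle\le\sqrt{j\delta}\,\|F\|\,\|G\|$. This is the first claim. The second follows from $\sum_jj(1-\gamma)^j\le\gamma^{-2}$.
\end{proof}

\end{document}
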